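\documentclass[a4paper,10pt,DIV=13]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,lmodern,enumitem,hyperref}
\setlist{nosep,leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathrm{E}}
\newcommand{\AD}{\mathsf{A}_2}
\newcommand{\X}{\mathsf{X}}
\newcommand{\rs}{r_\star}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
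\newcommand{\Bad}{\mathcal{B}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title{The hexagonal lattice is universally stable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every pair potential that is a completely monotonic function of the square distance, we prove that the energy of a planar configuration of density one exceeds that of the hexagonal lattice by at least a constant times its mean square local distance to the lattice. No smallness or periodicity is assumed. For Gaussians of every width, we find the best constant up to a universal factor. It follows that hexagonal lattices are the only stationary minimizers, and that they remain optimal for an open set of potentials. We build on the Gaussian certificates of OpenAI.
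\end{abstract}

\section{Introduction}
Let $f$ be a pair potential and let $\X\subset\R^2$ be a locally finite set of density one, meaning that $|\X\cap B_R|/|B_R|\to1$, where $B_R$ is the disk of radius $R$ around $0$. Its energy per point is
\[
\En_f(\X):=\liminf_{R\to\infty}\frac1{|\X\cap B_R|}\sum_{x,y\in\X\cap B_R,\ x\ne y}f(|x-y|).
\]
Suppose that $f$ is a completely monotonic function of the square distance (``c.m.s.d''). Lebl\'e \cite{Leb} showed that the hexagonal lattice $\AD$ is a local minimizer of $\En_f$, and OpenAI \cite{OAI} has since shown that it is a global one. This paper determines \emph{by how much} the lattice wins.

\subsection{The hexagonal lattice and the defect of a configuration}
The lattice $\AD$ has covolume $1$ and minimal distance $\rs:=(2/\sqrt3)^{1/2}$. Let $\LL$ be the set of its images under isometries. We identify configurations with counting measures and put
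\[
\|\mu\|_z:=\sup\Big\{\int g\,d\mu:\ g\text{ is $1$-Lipschitz and vanishes outside }B(z,5)\Big\},\qquad
\dd(z):=\inf_{\Lambda\in\LL}\|\X-\Lambda\|_z .
\]
Thus $\dd$ is at least of order $\gamma$ near a bond stretched by $\gamma$, and at least of order $1$ near a vacancy, a dislocation core or a grain boundary. The \emph{defect} of $\X$ is
\[
\Def(\X):=\liminf_{R\to\infty}\frac1{|B_R|}\int_{B_R}\min(1,\dd(z)^2)\,dz .
\]
We also consider stationary point processes $P$, with multiple points allowed and $f(0):=f(0^+)$. For those,
\[
\En_f(P):=\E\sum_{x\in\X\cap[0,1)^2}\ \sum_{y\in\X,\,y\neq x}f(|x-y|),\qquad \Def(P):=\E\,[\dd(0)^2].
\]
A periodic configuration becomes such a process after a uniform random translation.

\subsection{Main results}
Write $G_\alpha(x):=e^{-\pi\alpha|x|^2}$, let $\En_\alpha$ be the corresponding energy, and set
\[
\kappa_\alpha:=\alpha\,e^{-\pi\alpha\rs^2}\quad(\alpha\ge1),\qquad\qquad \kappa_\alpha:=\alpha^{-3}e^{-\pi\rs^2/\alpha}\quad(\alpha\le1).
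\]
Up to constants, $\kappa_\alpha$ is the pressure of the lattice in the first range and its shear modulus in the second.

\begin{theorem}\label{th:gauss}
There are universal constants $c,C>0$ such that the following holds for all $\alpha>0$.
\begin{enumerate}
\item Every stationary point process $P$ of intensity one satisfies
\begin{equation}\label{eq:main}
\En_\alpha(P)-\En_\alpha(\AD)\ge c\,\kappa_\alpha\,\Def(P).
\end{equation}
\item This is optimal: some periodic $\X$ of density one has $0<\En_\alpha(\X)-\En_\alpha(\AD)\le C\kappa_\alpha\Def(\X)$.
\end{enumerate}
\end{theorem}

By Bernstein's theorem, a c.m.s.d function is a mixture $f=\int G_\alpha\,dW_f(\alpha)$ with $W_f\ge0$. We always assume $f\ne0$ and $\En_f(\AD)<\infty$. Then $\kappa(f):=\int\kappa_\alpha\,dW_f(\alpha)$ is positive and finite.

\begin{theorem}\label{th:cm}
There is a universal $c>0$ such that the following holds for every c.m.s.d function $f$.
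\begin{enumerate}
\item For every configuration $\X$ of density one,
\begin{equation}\label{eq:cm}
\En_f(\X)-\En_f(\AD)\ge c\,\kappa(f)\,\Def(\X).
\end{equation}
The same holds for stationary processes of intensity one. Such a process minimizes $\En_f$ if and only if it is almost surely an element of $\LL$.
\item If $\mathbf p:\AD\to\R^2$ is $N\AD$-periodic and $\sup|\mathbf p|\le\rs/20$, then
\[
\En_f(\AD+\mathbf p)-\En_f(\AD)\ge c\,\kappa(f)\,\frac1{N^2}\sum_{x\in\AD/N\AD}\ \sum_{s\in\AD,\,|s|=\rs}|\mathbf p_{x+s}-\mathbf p_x|^2 .
\]
\end{enumerate}
\end{theorem}
For the Riesz potential $r^{-s}$ with $s>2$, the measure $W_f$ has density $\pi^{s/2}\alpha^{s/2-1}/\Gamma(s/2)$. The range $\alpha\ge1$ alone gives $\kappa(f)\ge c\,s\,\rs^{-s}$, uniformly in $s$.

The defect also bounds energies from above. With $\br x:=1+|x|$ and a large universal integer $N_0$, let
\[
\|\varphi\|:=\sup_x\ \br x^{N_0}\big(|\varphi|+|\nabla\varphi|+|\nabla^2\varphi|\big)(x).
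\]

\begin{theorem}\label{th:open}
Let $P$ be stationary, of intensity one and finite defect. For every radial $\varphi\in C^2(\R^2)$,
\begin{equation}\label{eq:lip}
|\En_\varphi(P)-\En_\varphi(\AD)|\le C\|\varphi\|\,\Def(P).
\end{equation}
Consequently, there is a universal $c>0$ such that, if $f$ is c.m.s.d and $\|\varphi\|\le c\,\kappa(f)$, the minimizers of $\En_{f+\varphi}$ among these processes are exactly those supported on $\LL$.
\end{theorem}
Complete monotonicity is therefore not needed for optimality. For instance, a Gaussian that is smoothly cut off at a large enough radius is a finite-range potential whose ground state is $\AD$.

\subsection{Connection with the literature}
Cohn and Kumar \cite{CK} conjectured that $\AD$ minimizes every c.m.s.d energy. Montgomery \cite{Mon} had proved this among lattices, and the analogues in dimensions $8$ and $24$ are proved in \cite{CKMRV}. The closest results are the following.
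\begin{itemize}
\item \cite{Leb} proves local minimality, with a quadratic lower bound, for displacements below a threshold that depends on $f$. For $G_\alpha$ the threshold is $1/\alpha$ when $\alpha$ is large, and is exponentially small in $1/\alpha$ when $\alpha$ is small.
\item \cite{OAI} proves the conjecture by constructing sharp auxiliary functions (``certificates'') for all Gaussians. It identifies the minimal value, but not the minimizers.
\item Faulhuber and Petersen \cite{FP} prove uniqueness among periodic configurations. They extract from \cite{OAI} the positivity margin that we use.
\item For the Coulomb energy on tori, Muratov and Simon \cite{MS} announce rigidity estimates in terms of the energy excess. In \cite{Abr}, certificates are used to obtain stability for the Abrikosov ratio and a defect bound for the logarithmic energy on the sphere.
\end{itemize}
We know of no earlier stability inequality covering all c.m.s.d potentials and all configurations.

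Our proofs rely on the computer-assisted preprint \cite{OAI}, through Proposition \ref{prop:cert} only. Our constants are not explicit. We claim optimality of $\kappa(f)$ for Gaussians, not for every mixture.

The margin of the certificates, combined with a Voronoi cell argument going back to Fejes T\'oth \cite{FT}, gives \eqref{eq:main} for $\alpha$ bounded below. As $\alpha\to0$ it loses a factor $\alpha$, and most of our work goes into recovering that factor. We borrow several tools: band-limited test functions and Bessel quadrature \cite{GL,Cohn}, geometric rigidity \cite{FJM}, Lipschitz truncation \cite{AF}, and the pointwise inequality of C\'ordoba and C\'ordoba \cite{CC}. The reduction of long bonds to nearest neighbors is in the spirit of Theil \cite{Theil}.

\subsection{Plan of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} recalls the certificates and states three geometric lemmas.
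\item Section \ref{sec:proofs} proves the theorems, assuming a deterministic estimate in a large disk (Proposition \ref{prop:box}).
\item Section \ref{sec:box} proves that estimate. The appendices prove the geometric lemmas.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
We write $A\lesssim B$ when $A\le CB$ with $C$ universal, and subscripts indicate further dependence. An exponent $C$ is universal and may change from line to line. We set $\w(x):=\br x^{-3}$ and $|g|_*(z):=\sup_{B(z,1)}|g|$. A function $h\ge0$ is \emph{slowly varying} if $h(y)\lesssim\br{y-z}^3h(z)$ for all $y,z$. This is the case for $\w*g$ whenever $g\ge0$.

The Fourier transform is $\hat g(k)=\int g(x)e^{-2\pi ik\cdot x}dx$, the \emph{spectrum} of $g$ is the support of $\hat g$, and $m(\PP)$ is the Fourier multiplier with symbol $m$. The dual of $\AD$ is a rotated copy of $\AD$. So, by Poisson summation, $g*\Lambda=\int g$ for all $\Lambda\in\LL$ when the spectrum of $g$ lies in the open disk $B_{\rs}$. We write $\X-1$ for $\X$ minus the Lebesgue measure.

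Fix a radial Schwartz function $\eta$ with spectrum in $B_{\rs/2}$, such that $0\le\hat\eta\le1$ and $\hat\eta=1$ on $B_{\rs/4}$. Let $\eta_\ell:=\ell^{-2}\eta(\cdot/\ell)$. Fix also a smooth radial $\rho_0$ with values in $[0,1]$, equal to $1$ on $B_{3\rs/2}$ and to $0$ outside $B_{5\rs/3}$. Note that $5/3<\sqrt3$. Finally, $T(k):=|k|^2-\rs^2$.

\subsection{The spectral measure}
A stationary process with finite energy or finite defect has $\E\,\X(B_1)^2<\infty$, which we assume from now on. Its spectral measure $S\ge0$ is defined by $\E|g*(\X-1)(0)|^2=\int|\hat g|^2dS$. At intensity one, for even Schwartz functions $\varphi$,
\begin{equation}\label{eq:parseval}
\En_\varphi(P)=\int\hat\varphi\,dS+\hat\varphi(0)-\varphi(0).
\end{equation}
For $\AD$, the measure $S=S_{\AD}$ is the sum of unit masses at the nonzero dual vectors.

For $0<\tau\le\tau_0:=10^{-4}$, choose a radial Schwartz function $\zeta_\tau$ with spectrum in $B_{\rs-\tau}$, such that $0\le\hat\zeta_\tau\le1$ and $\hat\zeta_\tau=1$ on $B_{\rs-2\tau}$. Define the slowly varying function
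\[
u:=\big(\w*|\zeta_\tau*(\X-1)|^2\big)^{1/2},\qquad\text{so that}\qquad \E u^2\lesssim S(B_{\rs-\tau}).
\]
If $g$ has spectrum in $\overline B_{\rs-2\tau}$, then $g=g*\zeta_\tau$. By Cauchy--Schwarz, such a $g$ satisfies, uniformly in $\tau$,
\begin{equation}\label{eq:u}
|g|\le\w(\cdot-z)\quad\Longrightarrow\quad\Big|\int g\,d(\X-1)\Big|\lesssim u(z).
\end{equation}

\subsection{The Gaussian certificates}
\begin{proposition}[\cite{OAI,FP}]\label{prop:cert}
For each $\alpha>0$ there is a real radial Schwartz function $g_\alpha$ such that $G_\alpha-g_\alpha$ and $\hat g_\alpha$ are nonnegative and vanish on $\AD\setminus\{0\}$, and $\hat g_\alpha(0)-g_\alpha(0)=\En_\alpha(\AD)$. Moreover
\begin{equation}\label{eq:margin}
\min\big(G_\alpha-g_\alpha,\ \hat g_\alpha\big)(x)\gtrsim\min(1,\alpha)\,\kappa_\alpha\,(\rs-|x|)_+^2 .
\end{equation}
\end{proposition}
The first part is \cite[Theorem 2.1 and Lemma 6.2]{OAI}. The margin comes from the proof of \cite[Lemma 5.2]{OAI}, and is recorded in the proof of \cite[Lemma 4.2]{FP} in the following form. For $\alpha\ge1$, put $k=\pi(\rs^2\alpha-2/5)$ and $s=|x|^2/\rs^2$. The two functions equal $ke^{-k}e^{-2\pi s/5}F_i(s)$ for $i=1,2$, where $F_i>0.000888$ on $[0,\frac12]$ and $F_i(s)>0.000888\,(1-s)^2$ on $[\frac12,1)$. For $\alpha<1$ and $\beta=1/\alpha$, one has $G_\alpha-g_\alpha=\beta\hat g_\beta$ and $\hat g_\alpha=\beta(G_\beta-g_\beta)$. These statements give \eqref{eq:margin}.

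\subsection{Comparison with a single lattice}
We use two elementary facts.
\begin{itemize}
\item If $h=\|\X-\Lambda\|_y$ is below a universal threshold, then in $B(y,4)$ the configuration $\X$ is obtained by moving each point of $\Lambda$ by $O(h)$. To see this, test against the distance to $\Lambda$, cut off near the boundary, and against plateau functions around the lattice points.
\item If $\Lambda,\Lambda'\in\LL$ are $h$-close in $B(z,4)$, then $\|\Lambda-\Lambda'\|_y\lesssim h\br{y-z}$ for all $y$.
\end{itemize}
Let $\D:=\w*\dd$.

\begin{lemma}\label{lem:chain}
For every $z$ there is $\Lambda_z\in\LL$ such that $\|\X-\Lambda_z\|_y\lesssim\br{y-z}^5\D(z)$ for all $y$.
\end{lemma}
\begin{proof}
In each square of a grid of mesh $1/10$, pick a point $z_i$ where $\dd$ is at most its average over the square, and an optimal lattice $\Lambda_i$ at that point. Then $\dd(z_i)\lesssim\br{z_i-z}^3\D(z)$. For adjacent squares, $\|\Lambda_i-\Lambda_{i'}\|_y\lesssim\br{y-z_i}(\dd(z_i)+\dd(z_{i'}))$. Let $\Lambda_z$ be the lattice chosen in the square of $z$. Split a test function on $B(y,5)$ into $O(1)$ pieces with small supports, and for each piece sum along a path of $O(\br{y-z})$ squares.
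\end{proof}
In particular $\dd\lesssim\D$, so $\Def(P)$ is comparable to $\E\D^2$. It vanishes if and only if $\X\in\LL$ almost surely.

We call $\X$ \emph{separated} if its points are at mutual distances at least $\rs/2$. In that case $\dd$ and $\D$ are bounded. An \emph{edge} is a pair $e=\{x,y\}\subset\X$ with $|x-y|<4\rs/3$, and its \emph{stretch} is $s(e):=|x-y|-\rs$. We have $|s(e)|\lesssim\D(x)$.

Suppose that $\X$ is separated, that $x\in\X\cap\Lambda$, and that $\|\X-\Lambda\|_y\le h\br{y-x}^5$ for all $y$. Let $\varrho:=ch^{-1/5}$ with $c$ small. In $B(x,10\varrho)$, the points of $\X$ are the $\lambda+p_\lambda$ for $\lambda\in\Lambda$, with $p_x=0$ and $|p_\lambda|\lesssim h\br{\lambda-x}^5$. Taylor's formula inside $B(x,\varrho)$ and the decay of $\Phi$ outside give
\begin{equation}\label{eq:taylor}
\int\Phi(y-x)\,d(\X-\Lambda)(y)=\sum_{\lambda\in\Lambda,\ 0<|\lambda-x|\le\varrho}\nabla\Phi(\lambda-x)\cdot p_\lambda+O(\|\Phi\|h^2).
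\end{equation}

\subsection{Three geometric lemmas}
The first lemma says that, at density one, every defect forces some points to be too close. Let $o(x):=\sum_{y\ne x}(\rs-|x-y|)_+$.
\begin{lemma}[Overlaps]\label{lem:overlap}
If $\X$ is separated, then $\D(z)\lesssim\sum_{x\in\X}\w(x-z)\,o(x)+u(z)$ for all $z$.
\end{lemma}

The second is a localized form of the fact that $\AD$ is a critical point of every radial energy. Let
\[
\sigma(x):=\sum_{e\ni x}s(e),\qquad e_\varphi(x):=\sum_{y\ne x}\varphi(x-y)-\En_\varphi(\AD).
\]
\begin{lemma}[First variation]\label{lem:first}
Let $\X$ be separated. Let $\chi$ be Lipschitz, with $\chi$ and $\nabla\chi$ rapidly decaying, and put $\mathcal R:=\int|\chi|_*\D^2+\int|\nabla\chi|_*\D$. Then
\begin{align}
\sum_{x\in\X}\chi(x)\sigma(x)&=-3\rs\int\chi\,(\eta*\X-1)+O(\mathcal R),\label{eq:sigma}\\
\sum_{x\in\X}\chi(x)e_\varphi(x)&=c_\varphi\int\chi\,(\eta*\X-1)+O(\|\varphi\|\mathcal R)\label{eq:ephi}
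\end{align}
for every radial $\varphi$, where $c_\varphi$ depends only on $\varphi$ and $|c_\varphi|\lesssim\|\varphi\|$.
\end{lemma}

The third says that smallness of $u$ alone forces the combinatorics of the lattice. We call $\X$ \emph{hexagonal on $B_R$} if its edges triangulate a neighborhood of $B_R$, with acute triangles whose sides exceed $0.9\,\rs$, and with six triangles around each point of $\X$ there.
\begin{lemma}[Triangulation]\label{lem:tri}
There is a universal $u_0>0$ such that the following holds for all $\tau\le\tau_0$.
\begin{enumerate}
\item For any configuration, $\X(B(z,1))\lesssim1+u(z)$. If $x\in\X$ and $u(x)\le u_0$, then no other point of $\X$ is within distance $\rs/2$ of $x$.
\item A separated stationary process is hexagonal on $B_{R}$, for $R$ large, with probability at least $1-CR^2\,\E u^2$.
\end{enumerate}
\end{lemma}

\subsection{Reduction to separated configurations}\label{sec:sep}
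Write $\X=\X'+\X''$, where $\X''$ consists of the points that have another point at distance less than $\rs/2$. Then $\X'$ is separated and stationary. Let $\Cl:=\E\,\X''(B_1)^2$. Passing from $\X$ to $\X'$ has the following effects.
\begin{itemize}
\item $\Def^{1/2}$ changes by $O(\Cl^{1/2})$.
\item If $m$ is supported in $B_{2\rs}$, then $m(\PP)(\X-1)$ changes by a field of mean square $O(\|m\|_\infty^2\Cl)$. Indeed, $|m|/\|m\|_\infty$ is dominated by a fixed Schwartz symbol.
\item The intensity changes by $O(\Cl)$ and $\En_\varphi$ changes by $O(\|\varphi\|\Cl)$, because $\X''(B_1)$ is an integer.
\end{itemize}
We have three bounds on $\Cl$:
\begin{equation}\label{eq:cl}
\Cl\lesssim\mathcal O:=\E\sum_{x\in\X\cap[0,1)^2}\sum_{y\ne x}(\rs-|x-y|)_+^2,\qquad \Cl\lesssim\Def(P),\qquad\Cl\lesssim\E u^2 .
\end{equation}
For the first, use squares of diameter less than $\rs/2$ and the inequality $n^2\le2n(n-1)$ for $n\ge2$. For the second, $\X(B_1)\lesssim1+\D(0)$, and $\X''(B_1)\ne0$ forces $\D(0)\gtrsim1$. The third follows in the same way from Lemma \ref{lem:tri}(1).

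\section{Proof of the theorems}\label{sec:proofs}
\subsection{The upper bound \eqref{eq:lip}}
Apply \eqref{eq:ephi} to $\X'$, with $\chi$ a cutoff of $B_R$ whose gradient is bounded and supported within distance $1$ of $\partial B_R$. Take expectations, divide by $|B_R|$ and let $R\to\infty$. If $\nu$ is the intensity of $\X'$, we get
\[
\En_\varphi(\X')-\nu\,\En_\varphi(\AD)=c_\varphi(\nu-1)+O\big(\|\varphi\|\Def(\X')\big).
\]
Section \ref{sec:sep} and the bound $\Cl\lesssim\Def(P)$ then give \eqref{eq:lip}.

\subsection{First case: $\alpha$ large}
We may assume $\En_\alpha(P)<\infty$. Write $G_\alpha=(G_\alpha-g_\alpha)+g_\alpha$ and apply \eqref{eq:parseval} to $g_\alpha$, as in the linear programming bound of \cite{CK}. By Proposition \ref{prop:cert},
\[
\En_\alpha(P)-\En_\alpha(\AD)=\En_{G_\alpha-g_\alpha}(P)+\int\hat g_\alpha\,dS\ \gtrsim\ \min(1,\alpha)\,\kappa_\alpha\big(\mathcal O+S(B_{\rs-\tau_0})\big).
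\]
Lemma \ref{lem:overlap}, applied to $\X'$ with $\tau=\tau_0$, and the bound $\Cl\lesssim\mathcal O$ give $\Def(P)\lesssim\mathcal O+S(B_{\rs-\tau_0})$. Hence, for all $\alpha>0$,
\begin{equation}\label{eq:weak}
\En_\alpha(P)-\En_\alpha(\AD)\gtrsim\min(1,\alpha)\,\kappa_\alpha\,\Def(P).
\end{equation}
This proves \eqref{eq:main} for $\alpha$ above any fixed positive threshold.

\subsection{Second case: $\alpha$ small}
Let $K:=\pi/\alpha$ be large. By \eqref{eq:parseval},
\[
\En_\alpha(P)-\En_\alpha(\AD)=\alpha^{-1}e^{-K\rs^2}\Delta,\qquad \Delta:=\int e^{-KT}\,d(S-S_{\AD}).
\]
The bound \eqref{eq:weak} reads $\Delta\gtrsim K\Def(P)$. We must show that $\Delta\gtrsim K^2\Def(P)$.

\paragraph{Step 1. The convex part of the Gaussian.}
Write $e^{-KT}=W+\varphi_K$, where
\[
W:=\rho_0\,(e^{-KT}-1+KT)\ge0,\qquad \varphi_K:=\rho_0\,(1-KT)+(1-\rho_0)e^{-KT}.
\]
The function $W$ vanishes on the support of $S_{\AD}$, and $\|\hat\varphi_K\|\lesssim K$. By \eqref{eq:parseval} and \eqref{eq:lip},
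\begin{equation}\label{eq:W}
\int W\,dS\le\Delta+CK\Def(P)\lesssim\Delta .
\end{equation}

\paragraph{Step 2. Two fields controlled by $\Delta$.}
Define
\[
\lambda_K(t):=\frac1{\pi^2}\int_0^K\frac{1-\cos(2\pi st)}{s^2}\,ds,\qquad m(t):=\lambda_K(t)-t .
\]
The integral over $(0,\infty)$ would give $|t|$, so $0\le|t|-\lambda_K(t)\le\min(|t|,1/K)$. Therefore
\[
|m(t)|\le2\max(-t,0)+\min(|t|,1/K).
\]
Also $m(0)=0$, and $|m^{(n)}|\lesssim_nK^{n-1}$ for $n\ge1$. Fix a smooth radial $\rho$, supported in $\rs/2<|k|<3\rs/2$ and equal to $1$ on $3\rs/4\le|k|\le5\rs/4$. Let
\[
U:=m(|\PP|-\rs)\,\rho(\PP)\,\X .
\]
We have $W\gtrsim K^2m(|k|-\rs)^2\rho^2$, and $W\ge e^{\tau K/2}$ on $B_{\rs-\tau}$ once $K$ is large in terms of $\tau$. So \eqref{eq:W} gives
\begin{equation}\label{eq:forcing}
\E|U|^2\lesssim K^{-2}\Delta,\qquad \E u^2\lesssim e^{-\tau K/2}\Delta .
\end{equation}
Since $\Cl\lesssim\E u^2$, these bounds also hold for $\X'$, and it is enough to bound $\Def(\X')$.

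\paragraph{Step 3. Conclusion.}
The following estimate is proved in Section \ref{sec:box}.
\begin{proposition}\label{prop:box}
For every $\epsilon\in(0,1)$ there are $\tau\le\tau_0$, $C_\epsilon$ and $K_\epsilon$ with the following property. Let $K\ge K_\epsilon$ and $L:=K^2$, and let $\X$ be separated and hexagonal on $B_{6L}$. Then
\[
\int_{B_L}\dd^2\le\epsilon\,\NN+C_\epsilon\,\FF,\qquad\text{where}\quad\NN:=\int\w(z/L)\,\D^2\,dz,\quad\FF:=\int\w(z/L)\,(u^2+|U|^2)\,dz .
\]
\end{proposition}
Apply this to $\X'$. When $\X'$ is not hexagonal on $B_{6L}$, use $\dd\lesssim1$ instead. Taking expectations and using Lemma \ref{lem:tri}(2) and \eqref{eq:forcing}, we find
\[
\Def(\X')\lesssim\epsilon\,\Def(\X')+C_\epsilon K^{-2}\Delta+(C_\epsilon+K^4)\,e^{-\tau K/2}\Delta .
\]
The left-hand side is finite. With $\epsilon$ a small universal constant and $K$ large, we obtain $\Def(P)\lesssim K^{-2}\Delta$. This completes the proof of \eqref{eq:main}.

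\subsection{Optimality}
Let $\alpha\ge1$. Delete one point of $\AD$ in each period of $N\AD$, and dilate by $t=(1-N^{-2})^{1/2}$ to restore the density. The defect is $\gtrsim N^{-2}$. The energy per point is at most $\En_\alpha(t\AD)$, which equals $\En_\alpha(\AD)+O(N^{-2}\kappa_\alpha)$ for $N$ large in terms of $\alpha$.

Let $\alpha\le1$, and take $\X=\mathrm{diag}(e^\gamma,e^{-\gamma})\AD$. Its defect is $\gtrsim\gamma^2$ for small $\gamma$. Here $\Delta$ is a sum over the dual lattice. Its first derivative at $\gamma=0$ vanishes by symmetry, and its second derivative is $O(K^2)$. So the excess energy is $O(\gamma^2\kappa_\alpha)$ for $\gamma$ small in terms of $\alpha$.

In both cases the excess is positive by \eqref{eq:main}. This proves Theorem \ref{th:gauss}.

\subsection{C.m.s.d functions: proof of Theorems \ref{th:cm} and \ref{th:open}}
For processes, integrate \eqref{eq:main} against $W_f$ and use Tonelli's theorem. Lemma \ref{lem:chain} then identifies the minimizers. Adding \eqref{eq:lip} gives the second part of Theorem \ref{th:open}.

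Now let $\X$ be a configuration of density one with $\En_f(\X)<\infty$, and let $R\to\infty$ along a sequence that realizes the lower limit. Let $P_R$ be the law of $(\X\cap B_R)-z$, with $z$ uniform in $B_R$. Since $f$ is bounded below on $(0,2]$, the number of points in a unit disk has bounded second moment under $P_R$. So a subsequence converges weakly, for the vague topology, to a stationary process $P$. Its intensity is one, by uniform integrability and the density assumption.

The function $f$ is an increasing limit of nonnegative continuous functions with compact support, so $\En_f(P)\le\En_f(\X)$. The function $\min(1,\dd(0)^2)$ is bounded and vaguely continuous, so $\Def(P)\ge\Def(\X)$. This proves \eqref{eq:cm}.

For part (2) of Theorem \ref{th:cm}, let $q=\mathbf p_{x+s}-\mathbf p_x$, and let $\|\cdot\|_2$ be the quadratic mean over $x$ and $s$. The periodic $2$-design inequality of \cite[Section 2.7]{Leb} states that $\|s\cdot q\|_2\ge\frac12\rs\|q\|_2$. Since $|q|\le\rs/10$, we get
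\[
\big\||s+q|^2-\rs^2\big\|_2\ge2\|s\cdot q\|_2-\tfrac{\rs}{10}\|q\|_2\ge0.9\,\rs\|q\|_2 .
\]
These bonds are edges, so the left-hand side is $\lesssim(\E\D^2)^{1/2}$ for the associated stationary process. Part (1) concludes the proof.

\section{Proof of Proposition \ref{prop:box}}\label{sec:box}
The idea is as follows. Smallness of $U$ says that the amplitude of each of the three basic waves of the crystal has a one-sided spectrum. This makes a certain current nonnegative, which means that the crystal cannot be stretched in any of three directions. Since the density is fixed, it cannot be strained at all on large scales (Step 2). Small strains on the lattice scale are then handled by linearization (Step 3), and large ones by a localized certificate (Step 4).

Unless a domain is indicated, $\|\cdot\|_2$ is the norm of $L^2(\R^2)$.

\paragraph{Step 0. Straightening the triangulation.}
Every vertex has degree six and the disk is simply connected. So we can map the triangles, one after the other, onto those of a lattice $\Lambda\in\LL$ containing $0$. This gives a continuous, orientation-preserving map $\Theta$ on $B_{6L}$, affine on each triangle, with $\Theta^{-1}(\Lambda)=\X\cap B_{6L}$. Its gradient is bounded, and $\operatorname{dist}(\nabla\Theta,SO(2))\lesssim\D$.

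By \cite[Theorem 3.1]{FJM}, for an $H^1$ map on a disk, the $L^2$ distance from the gradient to the nearest constant rotation is at most a universal constant times the $L^2$ norm of its pointwise distance to $SO(2)$. Rotate $\Lambda$ so that the identity is the rotation closest to $\nabla\Theta$ in $L^2(B_{3L})$. Then $\|\nabla\Theta-I\|^2_{L^2(B_{6L})}\lesssim\NN$, and the mean of $\nabla\Theta$ on $B_{3L}$ is symmetric.

Interpolate between $\Theta-\mathrm{id}$ and its mean with a cutoff at scale $L$, and use Poincar\'e's inequality. We obtain $v:\R^2\to\R^2$, equal to $\Theta-\mathrm{id}$ on $B_{5L}$ and constant outside $B_{6L}$, with
\[
|\nabla v|\lesssim1,\qquad\|\nabla v\|_2^2\lesssim\NN .
\]
Let $H:=\D+\w*|\nabla v|$. It is bounded and slowly varying, and $\int_{B_{6L}}H^2\lesssim\NN$. For $x\in\X\cap B_{4L+2}$ we have $\nabla\Theta=I+O(H(x))$ on $B(x,10)$, because $\nabla\Theta$ is constant on each triangle. With Lemma \ref{lem:chain}, this gives
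\begin{equation}\label{eq:oriented}
\|\X-(x+\Lambda)\|_y\lesssim\br{y-x}^5H(x)\qquad\text{for all }y\in\R^2 .
\end{equation}

\emph{Tails.} The symbols used below vary on scales no smaller than $1/K=L^{-1/2}$, so their kernels are $O_N(|x|^{-N})$ on $|x|\ge L$, for every $N$. Suppose such a kernel is applied at $z$ to a function bounded by $L^C\br{y-z}^CH(z)$. Then the points with $|y-z|\ge L$ contribute $O(L^{-10}H(z))$. We call such a term a \emph{tail}.

\paragraph{Step 1. Amplitudes and currents.}
Let $k_1,k_2,k_3$ be minimal vectors of the dual of $\Lambda$ with sum zero, and let $n_j:=k_j/\rs$. The function $A_j:=e^{2\pi ik_j\cdot v}$ has modulus one, and $A_j(x)=e^{-2\pi ik_j\cdot x}$ on $\X\cap B_{5L}$. For $2\le\ell\le K$, define
\[
a_j:=\eta_\ell*(e^{-2\pi ik_j\cdot}\,\X),\qquad b_j:=\eta_\ell*A_j,\qquad J_j:=\Re\big(\bar b_j\,(n_j\cdot\PP)\,b_j\big).
\]
Both $a_j$ and $b_j$ are bounded. We have $a_j-b_j=\eta_\ell*\gamma_j$, where $\gamma_j:=\eta*(e^{-2\pi ik_j\cdot}\,\X-A_j)$.

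Let $z\in B_{4L}$, and let $x\in\X$ be within distance $2$ of $z$. By Poisson summation, $\eta*(e^{-2\pi ik_j\cdot}(x+\Lambda))$ is the constant $A_j(x)$. So both terms of $\gamma_j(y)$ equal $A_j(x)+O(\br{y-z}^CH(z))$: the first by \eqref{eq:oriented}, the second by Poincar\'e's inequality. Hence $|\gamma_j(y)|\lesssim\br{y-z}^CH(z)$ for all $y$. In particular $\tilde\gamma_j:=\gamma_j\mathbf 1_{B_{4L}}$ satisfies $\|\tilde\gamma_j\|_2^2\lesssim\NN$, and $\gamma_j-\tilde\gamma_j$ produces only tails on $B_{3L}$. Thus
\begin{equation}\label{eq:ab}
\|a_j-b_j\|_{L^2(B_{3L})}+\ell\,\|\nabla(a_j-b_j)\|_{L^2(B_{3L})}\lesssim\sqrt\NN .
\end{equation}

\begin{claim}[The current is almost nonnegative]\label{cl:current}
On $B_{3L}$,
\begin{equation}\label{eq:current}
J_j\ge\tfrac12\lambda_K(n_j\cdot\PP)|b_j|^2-\Re\big(\bar b_j\,(\div Y_j+R_j)\big),
\end{equation}
where $Y_j$ has spectrum in $B_{1/\ell}$, $\|Y_j\|_2^2\lesssim\NN$, and $\|R_j\|^2_{L^2(B_{3L})}\lesssim\FF+L^{-20}\NN$.
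\end{claim}
\begin{proof}
By the definition of $\lambda_K$,
\[
\lambda_K(n_j\cdot\PP)\,b(x)=\frac1{2\pi^2}\int_0^K\frac{2b(x)-b(x+sn_j)-b(x-sn_j)}{s^2}\,ds .
\]
Since $2\Re\,\bar b\,(b-b')\ge|b|^2-|b'|^2$, we get $\Re(\bar b\,\lambda_K(n_j\cdot\PP)b)\ge\frac12\lambda_K(n_j\cdot\PP)|b|^2$, as in \cite{CC}. As $t=\lambda_K(t)-m(t)$, it remains to write $m(n_j\cdot\PP)b_j$ in the form $\div Y_j+R_j$.

Put $m_j(\omega):=m(|k_j+\omega|-\rs)$. On $B_{\rs/2}$ we have $|m_j(\omega)|\lesssim|\omega|$ and $|m(n_j\cdot\omega)-m_j(\omega)|\lesssim|\omega|^2$, because $m$ is uniformly Lipschitz. Decompose
\[
m(n_j\cdot\PP)b_j=\Big[\big(m(n_j\cdot\PP)-m_j(\PP)\big)b_j-m_j(\PP)\eta_\ell*\tilde\gamma_j\Big]+\Big[m_j(\PP)a_j-m_j(\PP)\eta_\ell*(\gamma_j-\tilde\gamma_j)\Big].
\]
The Fourier transform of the first bracket is supported in $B_{1/\ell}$ and is bounded by $C|\omega|\,(|\widehat{\nabla b_j}|+|\widehat{\tilde\gamma_j}|)$. So this bracket is $\div Y_j$, with $Y_j$ as stated. In the second bracket, $m_j(\PP)a_j=\eta_\ell*(e^{-2\pi ik_j\cdot}U)$ and the other term is a tail.
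\end{proof}

\paragraph{Step 2. The strain is small on large scales.}
\begin{claim}\label{cl:coarse}
Let $\delta>0$ be small. There is a power of two $\ell\ge1/\delta$, bounded above in terms of $\delta$ only, such that for $K$ large in terms of $\delta$,
\begin{equation}\label{eq:coarse}
\|\nabla a_j\|^2_{L^2(B_{3L})}+\|\nabla b_j\|^2_{L^2(B_{3L})}\lesssim\delta\NN+\FF\qquad(j=1,2,3).
\end{equation}
\end{claim}
\begin{proof}
\emph{1. Choice of $\ell$.} The function $H_0:=|\nabla v|+\D\mathbf 1_{B_{6L}}$ is bounded, and $\|H_0\|_2^2\lesssim\NN$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator and $\Bad_\ell:=\{\mathcal MH_0>\delta/\ell\}$. Summing over powers of two,
\[
\sum_\ell(\delta/\ell)^2|\Bad_\ell|\lesssim\|\mathcal MH_0\|_2^2\lesssim\NN .
\]
So among the first $\lceil\delta^{-3}\rceil$ powers of two above $1/\delta$, there is one for which $\Bad:=\Bad_\ell$ satisfies
\begin{equation}\label{eq:bad}
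|\Bad|\lesssim\delta\ell^2\NN .
\end{equation}
Let $\eta^\sharp$ be a majorant of $|\eta_\ell|_*+\ell|\nabla\eta_\ell|_*$ of the form $\ell^{-2}\phi(|\cdot|/\ell)$, with $\phi$ fixed, decreasing and rapidly decaying.

Put $V:=\eta_\ell*v$. Since $\mathcal M|\nabla V|\lesssim\mathcal MH_0$, the map $V$ is $O(\delta/\ell)$-Lipschitz on the complement of $\Bad$. Extend this restriction to an $O(\delta/\ell)$-Lipschitz map $V^\flat$ on $\R^2$. Then $\nabla V^\flat=\nabla V$ almost everywhere outside $\Bad$.

\emph{2. Currents are strains.} For $z\notin\Bad$, Poincar\'e's inequality gives $\int\eta^\sharp(z-y)|A_j(y)-A_j(z)|\,dy\lesssim\delta$. In particular $|b_j(z)-A_j(z)|\lesssim\delta$. Moreover
\[
\big(\bar b_j\nabla b_j-2\pi i\nabla(k_j\cdot V)\big)(z)=2\pi i\int\eta_\ell(z-y)\big(\bar b_j(z)A_j(y)-1\big)\nabla(k_j\cdot v)(y)\,dy,
\]
and by Cauchy--Schwarz this is $O(\sqrt\delta)\,(\eta^\sharp*H_0^2)^{1/2}(z)$. On $\Bad$ we use $|\nabla b_j|+|\nabla V^\flat|\lesssim1/\ell$ and \eqref{eq:bad}. Altogether,
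\begin{equation}\label{eq:currentstrain}
\big\|\bar b_j\nabla b_j-2\pi i\nabla(k_j\cdot V^\flat)\big\|_2^2\lesssim\delta\NN .
\end{equation}
The real part gives $\|\nabla|b_j|^2\|_2^2\lesssim\delta\NN$. The imaginary part shows that $J_j=\rs\,n_j\cdot(\nabla V^\flat)n_j$, up to an error of square norm $O(\delta\NN)$.

Now use \eqref{eq:current}, with $0\le\lambda_K(t)\le|t|$ and $\|\div Y_j\|_2\lesssim\sqrt\NN/\ell$. It shows that the negative part of $n_j\cdot(\nabla V^\flat)n_j$ has square norm $O(\delta\NN+\FF)$ on $B_{3L}$.

\emph{3. Incompressibility.} A triangle of $B_{5L}$ has area $\frac12+O(|\nabla v|)$, and its three stretches add up to $-\frac32\rs\div v+O(|\nabla v|^2)$. Take $\chi=\eta_\ell(z-\cdot)$ with $z\in B_{3L}$. Each edge lies in two triangles, so, up to a tail,
\[
\sum_x\chi(x)\sigma(x)=-3\rs\div V(z)+O\big(\eta^\sharp*(H_0^2+H_0/\ell)(z)\big).
\]
Comparing with \eqref{eq:sigma} gives $|\div V|\lesssim\eta^\sharp*(H_0^2+H_0/\ell+u)$ on $B_{3L}$, again up to a tail. Outside $\Bad$ we have $\eta^\sharp*H_0^2\lesssim\eta^\sharp*H_0\lesssim\delta/\ell$, hence $(\eta^\sharp*H_0^2)^2\lesssim\delta\,\eta^\sharp*H_0^2$. Together with \eqref{eq:bad}, this yields $\|\div V^\flat\|^2_{L^2(B_{3L})}\lesssim\delta\NN+\FF$.

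\emph{4. Korn's inequality.} The three quantities $n_j\cdot(\nabla V^\flat)n_j$ add up to $\frac32\div V^\flat$, and their negative parts are small. So each has square norm $O(\delta\NN+\FF)$ on $B_{3L}$. They determine the symmetric part of $\nabla V^\flat$. By Korn's inequality,
\[
\|\nabla V^\flat-\Omega\|^2_{L^2(B_{3L})}\lesssim\delta\NN+\FF,
\]
where $\Omega$ is the skew part of the mean of $\nabla V^\flat$ on $B_{3L}$. The mean of $\nabla v$ there is symmetric, so
\[
L^2|\Omega|\lesssim\int_\Bad\big(|\nabla V^\flat|+|\nabla V|\big)+\big\|\eta_\ell*\mathbf 1_{B_{3L}}-\mathbf 1_{B_{3L}}\big\|_2\|\nabla v\|_2\lesssim\sqrt\delta\,\ell\,\NN+\sqrt{\ell L\NN}.
\]
Multiply by $|\Omega|$, and use $|\Omega|\lesssim\delta/\ell$ in the first term and Young's inequality in the second. We get $L^2|\Omega|^2\lesssim(\delta+\ell/L)\NN$.

Since $|b_j|\ge\frac12$ outside $\Bad$, the bound on $\nabla b_j$ follows from \eqref{eq:currentstrain} and \eqref{eq:bad}. The bound on $\nabla a_j$ follows from \eqref{eq:ab}.
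\end{proof}

\paragraph{Step 3. Edges where the strain is small.}
\begin{claim}\label{cl:linear}
There is $\theta>0$, depending only on $\epsilon$, such that the following holds for $\tau$ small and $K$ large in terms of $\epsilon$. The sum of $s(e)^2$ over the edges with an endpoint $x\in B_{L+20}$ such that $H(x)\le\theta$ is $O(\epsilon\NN)+C_\epsilon\FF$.
\end{claim}
\begin{proof}
Take $\ell$ from Claim \ref{cl:coarse} with $\delta$ a small multiple of $\epsilon$, and let $\Phi_0(y):=\eta_\ell(y)e^{-2\pi ik_j\cdot y}$. We first construct a Schwartz function $\Phi_1$, with spectrum a compact subset of $B_{\rs}$, such that $\nabla\Phi_1=\nabla\Phi_0$ on $\Lambda\setminus\{0\}$. By Poisson summation, it suffices to solve
\[
\sum_{k\in\Lambda^*}(k+\omega)\,\hat\Phi_1(k+\omega)=k_j+\sum_{k\in\Lambda^*}(k+\omega)\,\hat\Phi_0(k+\omega)\qquad\text{for }\omega\in\R^2/\Lambda^*,
\]
where $\Lambda^*$ is the dual lattice. Near $\omega=0$ the right-hand side equals $\omega$, so we can take $\hat\Phi_1=1$ near the origin and $\hat\Phi_1=0$ near the other dual points. For $\omega\notin\Lambda^*$, the vectors $k+\omega$ of length less than $\rs$ span $\R^2$. Indeed, $-\omega$ lies in a closed triangle of $\Lambda^*$ and is not a vertex, so it is at distance less than $\rs$ from all three vertices. The equation can thus be solved smoothly near every $\omega$, and a partition of unity on the torus gives $\Phi_1$.

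Let $x\in\X\cap B_{2L}$. Then $e^{2\pi ik_j\cdot x}a_j(x)=\sum_{y\in\X}\Phi_0(y-x)$, and the same sum over $x+\Lambda$ equals $1$. Apply \eqref{eq:taylor} and \eqref{eq:oriented} to $\Phi_0-\Phi_1$, and \eqref{eq:u} to $\Phi_1$. For $\tau$ small, we get
\[
|a_j(x)-e^{-2\pi ik_j\cdot x}|\lesssim_\ell H(x)^2+u(x).
\]
Let $e=\{x,x'\}$ be an edge with $H(x)\le\theta$. Then $x'-x$ is close to a minimal vector of $\Lambda$, so
\[
|s(e)|\lesssim\sum_j\big|e^{-2\pi ik_j\cdot(x'-x)}-1\big|\lesssim\sum_j|a_j(x')-a_j(x)|+C_\ell\big(\theta H(x)+u(x)\big).
\]
Since $\nabla a_j=\eta*\nabla a_j$, the sum of $|a_j(x')-a_j(x)|^2$ over these edges is $\lesssim\|\nabla a_j\|^2_{L^2(B_{3L})}$, up to tails. By \eqref{eq:coarse}, the total is $O(\epsilon\NN+\FF)+C_\ell^2(\theta^2\NN+\FF)$. As $\ell$ is bounded in terms of $\epsilon$, we can choose $\theta$ as required.
\end{proof}

\paragraph{Step 4. Edges where the strain is large.}
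Let $Z:=\{z\in B_{L+20}:H(z)>\theta\}$, and let $z_1,\dots,z_n$ be a maximal $1$-separated subset of $Z$. Since $H$ is slowly varying, $n\lesssim\theta^{-2}\NN$.

Let $\xi_0$ be equal to $1$ on $B_{R_0}$, to $0$ outside $B_{R_1}$, and affine in $\log|x|$ in between. Put
\[
\xi:=\max_i\xi_0(\cdot-z_i),\qquad\chi:=\xi^2,\qquad\Gamma:=\big\||\nabla\xi|_*\big\|_2 .
\]
Then $\Gamma^2\lesssim n/\log(R_1/R_0)$ and $\|\chi\|_2^2\lesssim R_1^2\,n$, and $\xi$ is supported in $B_{2L}$ for $K$ large.

We fix $R_0:=10/(\theta\epsilon)$. The radius $R_1$ will be chosen after all other parameters except $K$, which is chosen last. Then any fixed multiple of one of
\[
\FF,\qquad\Gamma^2,\qquad\Gamma\sqrt{\NN+\FF},\qquad\|\chi\|_2\big(\sqrt\FF+L^{-10}\sqrt\NN\big)
\]
can be made at most $\epsilon\NN+C_\epsilon\FF$. We call such terms \emph{harmless}.

By Lemma \ref{lem:overlap} and Cauchy--Schwarz,
\begin{equation}\label{eq:cores}
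\sum_{x\in\X\cap Z}\D(x)^2\lesssim\sum_{x\in\X}\chi(x)\,o(x)^2+nR_0^{-2}+\FF,
\end{equation}
and $nR_0^{-2}\lesssim\epsilon\NN$. It remains to bound the first term on the right.

\begin{claim}\label{cl:cores}
For $\tau$ small, $\sum_x\chi(x)\,o(x)^2$ is $O(\epsilon\NN)$ plus harmless terms.
\end{claim}
\begin{proof}
\emph{1. An approximate packing certificate.} Let $\beta:=1/\epsilon$ and
\[
h:=\frac{\hat g_\beta}{\kappa_\beta},\qquad\varphi:=\frac1\beta\Big(\rho_0+(1-\rho_0)e^{-\pi\beta T}\Big),\qquad F:=\hat h-\varphi .
\]
By Proposition \ref{prop:cert}, $h\gtrsim(\rs-|x|)_+^2$ and $h$ vanishes on $\AD\setminus\{0\}$. Also $\hat h\le\beta^{-1}e^{-\pi\beta T}$, with equality on the shells of the lattice. Hence $F\le0$ outside $B_{\rs}$, $F$ vanishes on all shells, and its radial derivative at $\rs$ is $-2\pi\rs$. Moreover $\|\hat\varphi\|\lesssim\epsilon$.

We have $h=\hat F+\hat\varphi$, and $\sum_{\AD}\hat F=F(0)$ by Poisson summation. Therefore
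\[
o(x)^2\lesssim\sum_{y\ne x}h(x-y)=F(\PP)(\X-1)(x)+e_{\hat\varphi}(x).
\]
By \eqref{eq:ephi}, $\sum\chi\,e_{\hat\varphi}$ is $O(\epsilon\NN)$ plus harmless terms. We must bound $\sum\chi\,F(\PP)(\X-1)$ from above.

\emph{2. Splitting $F$.} Take $\ell$ from Claim \ref{cl:coarse}, with $\delta$ to be chosen in terms of $\epsilon$. Let
\[
F_j(k):=F(k)\big(\hat\eta_\ell(k-k_j)^2+\hat\eta_\ell(k+k_j)^2\big).
\]
With a smooth radial partition of unity, write $F-\sum_jF_j=F_{\rm in}+F_{\rm thin}+F_{\rm out}$. The three terms are supported in $|k|\le\rs-2\tau$, in $||k|-\rs|\le3\tau$ and in $|k|\ge\rs+2\tau$ respectively, and $F_{\rm out}\le0$. By \eqref{eq:u}, the contribution of $F_{\rm in}$ is harmless.

Every other piece $M$ is real and even, and vanishes at $0$. Symmetrizing in $x$ and $y$ gives
\[
\sum_x\chi(x)\,M(\PP)\X(x)=\int M\,|\widehat{\xi\X}|^2+\frac12\sum_{x,y}\big(\xi(x)-\xi(y)\big)^2\hat M(x-y).
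\]
The last sum is $O_M(\Gamma^2)$, which is harmless. For $M=F_{\rm out}$ the integral is nonpositive.

\emph{3. The thin annulus.} We have $|F_{\rm thin}|\lesssim_\beta\tau$, and $F_{\rm thin}$ vanishes within distance $\rs/(4\ell)$ of $\Lambda^*$. Choose a smooth compactly supported symbol $M_0$, independent of $\tau$, which vanishes on $\Lambda^*$ and equals $1$ on the support of $F_{\rm thin}$. Then $M_0(\PP)(x+\Lambda)=0$, so $|M_0(\PP)\X|\lesssim_\ell H$ on $B_{2L}$ by \eqref{eq:oriented}. Commuting $M_0(\PP)$ with $\xi$ costs $O_\ell(\Gamma)$ in $L^2$. Thus
\[
\int F_{\rm thin}\,|\widehat{\xi\X}|^2\lesssim_{\beta,\ell}\tau\,(\NN+\Gamma^2).
\]
Once $\delta$ is fixed, we take $\tau$ small enough for this to be $O(\epsilon\NN)$ plus a harmless term.

\emph{4. Near the dual lattice.} Let $f_j:=\eta_\ell*(e^{-2\pi ik_j\cdot}\,\xi\X)$. Since $F(k_j+\omega)=-2\pi\rs\,n_j\cdot\omega+O_\beta(|\omega|^2)$,
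\[
\int F_j\,|\widehat{\xi\X}|^2=-4\pi\rs\int\bar f_j\,(n_j\cdot\PP)f_j+O_\beta(\|\nabla f_j\|_2^2).
\]
Commuting with $\xi$ shows that $f_j-\xi a_j$ is $O_\ell(\Gamma)$ in $H^1(\R^2)$. By \eqref{eq:ab} and \eqref{eq:coarse},
\[
\|\xi(a_j-b_j)\|_2\lesssim\sqrt\NN,\qquad\|\nabla(\xi a_j)\|_2+\|\nabla(\xi b_j)\|_2+\|\nabla(\chi b_j)\|_2\lesssim\Gamma+\sqrt{\delta\NN+\FF}.
\]
The operator $n_j\cdot\PP$ is symmetric, so we may replace $f_j$ by $\xi b_j$ in the main term. Since $\xi$ is real, that term becomes $-4\pi\rs\int\chi J_j$. All errors so far are $O_\beta(\sqrt\delta\,\NN)$ plus harmless terms.

Finally, multiply \eqref{eq:current} by $\chi$ and integrate by parts:
\[
-\int\chi J_j\lesssim\|\nabla\chi\|_2\,\big\||b_j|^2-1\big\|_2+\|\nabla(\chi b_j)\|_2\,\|Y_j\|_2+\|\chi\|_2\,\|R_j\|_{L^2(B_{3L})}.
\]
Here $\||b_j|^2-1\|_2\lesssim\|b_j-A_j\|_2\lesssim\ell\sqrt\NN$. So the right-hand side is also $O(\sqrt\delta\,\NN)$ plus harmless terms. Choosing $\delta$ small in terms of $\epsilon$ proves the claim.
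\end{proof}

\paragraph{Step 5. Conclusion.}
In the triangulated region, $\dd(z)\lesssim\sum_{e\subset B(z,10)}|s(e)|$. Indeed, a triangulation of degree six with almost equilateral triangles is laid out, one triangle after the other, close to a lattice. Edges with an endpoint in $B_{L+20}\setminus Z$ are covered by Claim \ref{cl:linear}. Those with an endpoint in $Z$ are covered by $|s(e)|\lesssim\D$, \eqref{eq:cores} and Claim \ref{cl:cores}. Hence $\int_{B_L}\dd^2\le C\epsilon\NN+C_\epsilon\FF$ with $C$ universal. Renaming $\epsilon$ proves Proposition \ref{prop:box}. \qed

\appendix
\section{Proof of Lemmas \ref{lem:overlap} and \ref{lem:first}}
Let $\X$ be separated. Let $C_x$ be the Voronoi cell of $x$ intersected with $B(x,0.6\,\rs)$, and let $\mathcal V$ be the part of the plane not covered by these cells. For $\X\in\LL$ the cells are regular hexagons and $\mathcal V$ is negligible, since $0.6>1/\sqrt3$.

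\subsection{Area balance}
Define the vector measure $M_\X:=\sum_x\int_{C_x}\int_0^1(y-x)\,\delta_{x+t(y-x)}\,dt\,dy$. For a smooth function $g$ with $|g|+|\nabla g|\le C_g\w$,
\begin{equation}\label{eq:area}
\int_{\mathcal V}g+\sum_xg(x)\big(|C_x|-1\big)=-\int g\,d(\X-1)-\int\nabla g\cdot dM_\X .
\end{equation}
We claim that
\begin{equation}\label{eq:M}
|\eta*M_\X|\lesssim\D .
\end{equation}
Indeed, $\|M_\X-M_{\Lambda_z}\|_y\lesssim\br{y-z}^5\D(z)$ by Lemma \ref{lem:chain}. When the right-hand side is small, the cells near $y$ differ from those of $\Lambda_z$ by that order, and otherwise we use that both measures have bounded local mass. Moreover $M_{\Lambda_z}$ is periodic with mean zero, so $\eta*M_{\Lambda_z}=0$.

If $x$ has exactly six neighbors, let $\dev(x)$ be the smaller of $1$ and their distance to the nearest regular hexagon of center $x$ and side $\rs$. Otherwise let $\dev(x)=1$. When $\dev(x)$ is small, a first-order expansion gives
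\begin{equation}\label{eq:cell}
|C_x|-1=\frac{\sigma(x)}{3\rs}+O(\dev(x)^2),
\end{equation}
because each side of the cell has length $\rs/\sqrt3=2/(3\rs)$ and moves by half a stretch.

\subsection{Proof of Lemma \ref{lem:overlap}}
\paragraph{Step 1. One cell.} We show that
\begin{equation}\label{eq:onecell}
|C_x|-1\ge c\,\dev(x)-C\sum_{y\in\X\cap B(x,3)}o(y).
\end{equation}
Suppose first that $\dev(x)$ is small. To first order, the six edges joining consecutive neighbors of $x$ also have total stretch $\sigma(x)$. So $|C_x|-1$ is a positive multiple of the total stretch of all twelve edges, up to $O(\dev(x)^2)$. These twelve lengths determine the figure, so $\sum|s(e)|\gtrsim\dev(x)$. Negative stretches are bounded by overlaps, and \eqref{eq:onecell} follows.

If the overlaps are not small, \eqref{eq:onecell} is trivial. In the remaining case, by compactness, it suffices to show that $|C_x|>1$ when there are no overlaps and $\dev(x)\neq0$. This is the classical argument of \cite{FT}. Without overlaps, the bisectors cut disjoint caps from $B(x,\rs/\sqrt3)$, each of half-angle at most $\pi/6$. The area of a cap is a strictly convex function of its half-angle in this range. So the remaining area is at least $1$, with equality only for six caps of half-angle $\pi/6$.

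\paragraph{Step 2. Averaging.} We have $\dd(z)\lesssim\sum_{x\in B(z,10)}\dev(x)+|\mathcal V\cap B(z,10)|$. Indeed, if the right-hand side is small, there is a point of $\X$ near $z$, and its almost regular neighborhood propagates from point to point.

Let $\vartheta$ be the convolution of $\w$ with the square of a nonzero real Schwartz function with spectrum in $B_{\rs/8}$. Then $\vartheta$ is comparable to $\w$, $|\nabla\vartheta|\lesssim\vartheta$, and $\vartheta=\eta*\vartheta$. Apply \eqref{eq:area} to $g=\vartheta((\cdot-z)/t)$ with $t\ge1$. By \eqref{eq:onecell}, \eqref{eq:M} and \eqref{eq:u},
\[
\int g\,\dd\lesssim\sum_xg(x)\,o(x)+C_t\,u(z)+\frac1t\int g\,\D .
\]
Since $g*\w\lesssim g$ uniformly in $t$, we have $\int g\,\D\lesssim\int g\,\dd<\infty$. A large universal $t$ lets us absorb the last term. As $g$ is then comparable to $\w(\cdot-z)$, the lemma follows. \qed

\subsection{Proof of Lemma \ref{lem:first}}
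\paragraph{Step 1. Nearest neighbors.} We have $\dev\lesssim\D$, $|\sigma|\lesssim\D$ and $\mathbf 1_{\mathcal V}\lesssim\D^2$. Also $|C_x|-1=\sigma(x)/(3\rs)+O(\D(x)^2)$ for all $x$, by \eqref{eq:cell} when $\D(x)$ is small and trivially otherwise. Apply \eqref{eq:area} to $g=\eta*\chi$ and use \eqref{eq:M}. Replacing $g$ by $\chi$ in $\sum g\,\sigma$ costs $O(\int|\nabla\chi|_*\D)$, because $\D$ is slowly varying. This proves \eqref{eq:sigma}.

\paragraph{Step 2. Higher shells.} Let $R$ be the radius of a shell of $\AD$. The linear form $p\mapsto\sum_{|\lambda|=R}\lambda\cdot(p_\lambda-p_0)$ vanishes on infinitesimal rigid motions. Modulo these motions, $p$ is recovered on $B_R$ from the linearized stretches of the edges in $B_{R+3}$, one triangle at a time, with a bound polynomial in $R$. By duality, the form is a combination of these linearized stretches, with coefficients $a^R_e=O(R^C)$. After averaging, we may assume that $a^R$ is invariant under the symmetries of $\AD$ that fix $0$.

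Now let $x\in\X$ with $\D(x)$ small, and translate $\Lambda_x$ by $O(\D(x))$ so that it contains $x$. Apply \eqref{eq:taylor} with $h=C\D(x)$, and call $\varrho(x)$ the corresponding radius. For $R\le\varrho(x)$, the labelling of $\X$ by $\Lambda_x$ transports $a^R$ to coefficients $a_e^R(x)$ on the edges of $\X$. By invariance, these do not depend on how $\Lambda_x$ is identified with $\AD$. We obtain
\[
e_\varphi(x)=\sum_{R\le\varrho(x)}\frac{\varphi'(R)}R\sum_ea_e^R(x)\,s(e)+O\big(\|\varphi\|\D(x)^2\big).
\]
This also holds, with an empty sum, when $\D(x)$ is not small.

Fix $R$, multiply by $\chi(x)$, and sum first over the points $x$ with $\varrho(x)\ge R$, for a fixed edge $e$. Replacing $\chi(x)$ by the mean of $\chi$ over the endpoints of $e$ costs $O(R^C\mathcal R)$ in total. There are then two cases.
\begin{itemize}
\item If $\D\le cR^{-C}$ at $e$, then $\X$ is a small perturbation of a single lattice on the disk of radius $10R$ around $e$, and every $x$ in that disk has $\varrho(x)\ge R$. All edges of a lattice are equivalent under its symmetries, so $\sum_xa_e^R(x)$ equals a constant $c_R=O(R^C)$.
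\item Otherwise $|s(e)|\lesssim R^C\D^2$, and such edges contribute $O(R^C\mathcal R)$.
\end{itemize}
So the shell contributes $\frac{\varphi'(R)}{R}\big(\frac{c_R}2\sum\chi\,\sigma+O(R^C\mathcal R)\big)$. For $N_0$ large, summing over $R$ and using \eqref{eq:sigma} gives \eqref{eq:ephi}. \qed

\section{Proof of Lemma \ref{lem:tri}}
\paragraph{Step 1. Two band-limited functions.}
Let $c_0:=1.104$, and define $r'$ by $\pi r'^2/4=1/c_0$. Then $r'<1.0740<\rs-2\tau_0$. Let $j_1=3.83170\ldots<j_2<\dots$ be the positive zeros of the Bessel function $J_1$. For $y\in\R^2$, write $z=\pi r'|y|$ and $t=z^2/j_1^2$. Set
\[
\mathcal K:=\frac{2J_1(z)}z=\sum_{n\ge0}\frac{(-z^2/4)^n}{n!\,(n+1)!}=(1-t)\Psi,\qquad\Psi:=\prod_{n\ge2}\Big(1-\frac{z^2}{j_n^2}\Big).
\]
By Lommel's integrals \cite{Wat}, $\mathcal K$ and $t\Psi$ are the averages over $k\in B_{r'/2}$ of $e^{2\pi ik\cdot y}$ multiplied by $1$ and by $-J_0(2j_1|k|/r')/J_0(j_1)$ respectively. These two weights are orthonormal for that average. Hence
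\[
\mathcal K*\mathcal K=c_0\mathcal K,\qquad\int(t\Psi)^2=c_0,\qquad\int\mathcal K\,t\Psi=0 .
\]
Both functions are $O(\br y^{-3/2})$, so \eqref{eq:u} applies to products of two of them. Using $\mathcal K^2$, we get $\X(B(z,1))\lesssim1+u(z)$. We also see that a separated configuration with $u(0)\le u_0$ has a point within a universal distance of $0$. Call $x\in\X$ \emph{quiet} if $u(x)\le u_0$, where $u_0$ is small enough for what follows.

\paragraph{Step 2. Forbidden distances.}
Let $x$ be quiet, let $y$ be another point of $\X$ with $t(y-x)\le9/4$, and let $\kappa:=\mathcal K(y-x)$. Test against $(\mathcal K(\cdot-x)\pm\mathcal K(\cdot-y))^2$, where $\pm\kappa=|\kappa|$, and keep only the points $x$ and $y$:
\[
2(1+|\kappa|)^2\le2c_0(1+|\kappa|)+Cu_0,\qquad\text{so that}\qquad|\kappa|\le0.105 .
\]
The power series gives $\mathcal K>0.109$ at $t=0.78$, $\mathcal K<-0.118$ at $t=1.5$, and $\mathcal K<-0.110$ at $t=2.25$. By the product formula, $\mathcal K$ is decreasing in $t$ on $[0,1]$, and $|\mathcal K|$ is log-concave on $(1,3)$, since $j_2^2>3j_1^2$. Therefore
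\begin{equation}\label{eq:forbidden}
t(y-x)\notin[0,\,0.78]\cup[1.5,\,2.25].
\end{equation}
The value $t=0.78$ corresponds to a distance above $0.93\,\rs$, which proves part (1). The distance $4\rs/3$ corresponds to $t=1.59\ldots$, so the edges at $x$ all have $0.78<t<1.5$.

\paragraph{Step 3. A quiet point has at least six neighbors.}
Consider
\[
q:=(t-\tfrac12)(\tfrac94-t)\Psi^2=\tfrac12(t\Psi-\mathcal K)\big(\tfrac94\mathcal K+\tfrac54t\Psi\big).
\]
Its integral is $-c_0/2$, and $q(0)=-9/8$. So, for a quiet point $x$,
\[
\sum_{y\ne x}q(y-x)\ge\tfrac98-\tfrac{c_0}2-Cu_0>0.57 .
\]
Points with $t\ge9/4$ contribute nonpositive terms. By \eqref{eq:forbidden}, all others are neighbors of $x$.

Rayleigh's sums $\sum j_n^{-2}=1/8$ and $\sum j_n^{-4}=1/192$ \cite{Wat}, with $\log(1-a)\le-a-a^2/2$, give $\Psi^2\le e^{-1.67t-0.12t^2}$ on $[0,3]$. The logarithm of $(t-\frac12)(\frac94-t)e^{-1.67t-0.12t^2}$ is concave. At $t=0.9$ this function is below $0.1091$, and its logarithmic derivative lies in $(-0.13,0)$. So $q<0.111$ for $0.78\le t\le1.5$. Since $5\times0.111<0.57$, there are at least six neighbors.

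\paragraph{Step 4. Euler's formula.}
Let $\X$ be separated and stationary, and consider the graph of edges between quiet points. Since $1.5<2\times0.78$, its triangles are acute. Its edges do not cross, because two crossing edges would be the diagonals of a quadrilateral, which has an angle of at least $\pi/2$.

Restrict the graph to a disk of radius $R'$, and let $|\phi|$ be the boundary length of a face $\phi$. Euler's formula gives
\[
\sum_\phi(|\phi|-3)+\frac12\sum_x(\deg x-6)\le0 .
\]
By Step 3, a vertex has degree less than six only if it is near the boundary or near a point that is not quiet. Also $|\phi|-3\ge|\phi|/4$ for faces of length at least four, and shorter faces are triangles, apart from $O(1)$ degenerate cases.

Call a point \emph{regular} if it is quiet, has degree six and is surrounded by triangular faces. Letting $R'\to\infty$, we see that the intensity of irregular points is at most a constant times that of non-quiet points. By Chebyshev's inequality, it is $O(\E u^2)$.

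So, with probability at least $1-CR^2\,\E u^2$, we have $u(0)\le u_0$ and all points of $\X\cap B_{2R}$ are regular. On this event, the union of the triangles is nonempty, open and closed in $B_{2R-4}$, so it covers that disk. This proves part (2). \qed

\begin{center}\small
\begin{tabular}{ll}
\multicolumn{2}{c}{\textbf{Table of notation}}\\\hline
$\rs$, $\LL$ & Minimal distance of $\AD$; set of its isometric copies.\\
$\dd$, $\D$, $\Def$ & Local distance to $\LL$; its average $\w*\dd$; its mean square.\\
$s(e)$, $\sigma(x)$, $o(x)$ & Stretch of an edge; total stretch at $x$; overlap at $x$.\\
$S$, $u$, $U$ & Spectral measure; fields measuring the spectrum inside $B_{\rs}$ and near its boundary.\\
$K$, $L$, $\NN$, $\FF$ & $\pi/\alpha$; $K^2$; weighted integrals of $\D^2$ and of $u^2+|U|^2$ at scale $L$.\\
$a_j$, $b_j$, $J_j$ & Amplitudes at scale $\ell$; their current.\\\hline
\end{tabular}
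\end{center}

\end{document}
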